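\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dw}{\partial_\omega}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}

\title{The KAM theorem for potentials with $3d/2$ derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how smooth a weak periodic potential in dimension $d$ must be for invariant tori to fill most of phase space. The critical number of derivatives is $3d/2$, on both the Sobolev and the H\"older scale, whereas $2d$ is known to be critical for a torus of prescribed frequency. The proof uses a loss of memory mechanism resembling that behind the Boltzmann-Grad limit of the periodic Lorentz gas.
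\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The KAM theorem says that most invariant tori of a nondegenerate integrable system survive a small perturbation. It was discovered by Kolmogorov \cite{Kol} for analytic Hamiltonians. Since Moser \cite{Mos62} extended the theory to finitely differentiable systems, a basic question has been how many derivatives it requires. With $d$ degrees of freedom, a torus with sufficiently Diophantine frequency persists under $C^r$-small perturbations if $r>2d$; see Moser \cite{Mos70} and Salamon \cite{Sal}. P\"oschel \cite{Pos} obtained a set of tori of large measure for $r>3d-1$, and Bounemoura \cite{Bou} and Koudjinan \cite{Kou} did so for $r>2d$. For refinements at the endpoint see \cite{Her86,Alb}.

Cheng and Wang \cite{CW}, following Herman's work on twist maps \cite{Her83}, proved that a torus of prescribed frequency can be destroyed by a perturbation which is small in $C^r$ for any given $r<2d$. Their perturbation depends on the frequency. The constructions of Herman \cite{Her90} and Wang \cite{Wang}, which destroy all tori at once, require $r<d+1$. This leaves open the regularity at which the measure-theoretic conclusion of the KAM theorem breaks down. We know of no earlier theorem that produces tori for all small perturbations in a class $C^r$ with $r<2d$. In this paper we settle the question for a particle in a periodic potential, apart from the endpoint.

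To fix notation, let $d\geq2$, $\T^d=\R^d/\Z^d$, and consider the Hamiltonian
\begin{equation}
H_V(q,p)=\tfrac12|p|^2+V(q),\qquad (q,p)\in\T^d\times\R^d .
\end{equation}
We take $V$ to have mean zero and put $\|V\|_{H^r}^2=\sum_k|k|^{2r}|\widehat V(k)|^2$. If $r>3d/2$ then $H^r\subset C^2$, so the flow is well defined. An \emph{invariant graph} is a flow-invariant set $\{p=P(q)\}$, where $P\cdot dq$ is a closed $C^1$ one-form on $\T^d$. It is a \emph{KAM torus} if the flow on it is $C^1$-conjugate to a linear flow with Diophantine frequency. We write $B_R$ for the closed ball of radius $R$ about $0$ in $\R^d$.

\subsection{Invariant tori for rough potentials}

The main result is the following.

\begin{thm}\label{thmMain}
Let $r>3d/2$, $R\geq1$ and $\ve>0$. There is $c>0$ such that, whenever $\|V\|_{H^r}\leq c$, the KAM tori of $H_V$ cover $\T^d\times B_R$ up to a set of Lebesgue measure less than $\ve$.
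\end{thm}

\begin{remark}
As $C^r\subset H^{r'}$ for $r'<r$, the theorem also holds with $C^r$ in place of $H^r$. For instance, $C^{3+\epsilon}$ replaces $C^{4+\epsilon}$ when $d=2$, and $C^{9/2+\epsilon}$ replaces $C^{6+\epsilon}$ when $d=3$. There is no conflict with \cite{CW}, because the set of surviving frequencies depends on $V$.
\end{remark}

\begin{remark}
Rescaling the momentum shows that for every $V\in H^r$ with $r>3d/2$, small or not, the proportion of $\T^d\times B_R$ covered by KAM tori tends to one as $R\to\infty$.
\end{remark}

\subsection{Optimality of the exponent}

Below $3d/2$ the conclusion fails on both scales.

\begin{thm}\label{thmHolder}
Let $0\leq r<3d/2$, $R\geq1$ and $\ve>0$. There are smooth potentials $V$ of arbitrarily small $C^r$ norm such that the points of $\T^d\times B_R$ lying on invariant graphs are contained in a closed set of measure less than $\ve$.
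\end{thm}

\begin{thm}\label{thmSobolev}
Let $0\leq r<3d/2$ and $R\geq1$. There are smooth potentials $V$ of arbitrarily small $H^r$ norm such that no invariant graph meets $\T^d\times B_R$.
\end{thm}

\begin{remark}
Theorem \ref{thmSobolev} uses Herman's device \cite{Her83,Her90} of prescribing a Laplacian with a tall positive part and a shallow negative part. We make no claim about $r=3d/2$, or about perturbations that depend on $p$.
\end{remark}

\begin{remark}
The exponent agrees with Chirikov's heuristic criterion \cite{Chi}. The $k$th resonance has width of order $|\widehat V(k)|^{1/2}$, and by H\"older's inequality these widths are summable if $V\in H^r$ with $r>3d/2$.
\end{remark}

\subsection{Relation with the periodic Lorentz gas}

Marklof and Str\"ombergsson \cite{MS} proved that the motion in a lattice of scatterers of radius $\rho$ converges, on the time scale $\rho^{1-d}$, to a Markov process with memory two. Extensions to other scatterer configurations and shapes are given in \cite{MS24,LM}. The scaling already suggests our exponent. A deflection of size $\rho^d$ displaces the particle by one scatterer radius during a mean free flight, and a bump of height $\rho^d$ and range $\rho$ has $H^r$ norm of order $\rho^{3d/2-r}$.

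Our argument resembles the method of \cite{MS} for proving loss of memory. One works with narrow beams of trajectories whose velocities have a regular density. The flight maps of such a beam have small distortion, so its next encounter with the fine structure of the medium is independent of the earlier ones. Since this estimate is uniform over all beams, it can be iterated, at the cost of discarding a small set of velocities.

Here the beams surround the tori of a truncated potential, and the scatterers are the high Fourier modes of $V$. Equidistribution in the space of lattices is replaced by non-stationary phase, and no theorem of \cite{MS} is needed. The outcome is square-root cancellation in time integrals of the high modes along most tori. This is a long-time relative of velocity averaging \cite{GLPS}, and it saves $d/2$ derivatives.

\subsection{Outline of the paper}

Section \ref{secTori} contains the local theory near one analytic torus. The loss of memory estimate, Proposition \ref{propMemory}, is proved in Section \ref{secMemory}. In Section \ref{secConv} we combine it with Moser's method of analytic approximation to obtain Theorem \ref{thmMain}. Theorems \ref{thmHolder} and \ref{thmSobolev} are proved in Section \ref{secCounter}.

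\section{Regular tori}\label{secTori}

We use Euclidean norms for vectors and operator norms for matrices. Set $\Sigma_\delta=\{\theta\in\mathbb C^d:\max_i|\operatorname{Im}\theta_i|<\delta\}$ and $\|f\|_\delta=\sup_{\Sigma_\delta}|f|$. Holomorphic functions on $\Sigma_\delta$ are taken to be real on $\R^d$. We write $\av f$ for the mean over $\T^d$, and $\dw=\omega\cdot\nabla$. A vector $\omega$ is $(\gamma,\tau)$-Diophantine if $|k\cdot\omega|\geq\gamma|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. For such $\omega$ and periodic $f$ with $\av f=0$, the solution of $\dw u=f$, $\av u=0$, satisfies R\"ussmann's estimate \cite{Rus}
\begin{equation}\label{russ}
\|u\|_{\delta-\sigma}\leq C(d,\gamma,\tau)\,\sigma^{-\tau}\|f\|_\delta\qquad(0<\sigma<\delta\leq2).
\end{equation}

\subsection{Coordinates near a torus}

Let $U$ be a real trigonometric polynomial.

\begin{defn}
A \emph{regular torus} of $H_U$, of frequency $\omega$ and width $\delta$, is an invariant graph $\{p=P(q)\}$ whose orbits are $q(t)=h(\theta+t\omega)$, where $h-\id$ is periodic and holomorphic on $\Sigma_\delta$, and $\|Dh-1\|_\delta\leq(100d)^{-1}$.
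\end{defn}

Then $P\circ h=\dw h$, and since $P\cdot dq$ is closed, the coordinates
\begin{equation}\label{coords}
q=h(\theta),\qquad p=\dw h(\theta)+Dh(\theta)^{-\mathsf T}I
\end{equation}
are symplectic. The energy is constant on any invariant graph, because the Hamiltonian vector field is tangent to this Lagrangian manifold. Hence, up to an additive constant,
\begin{equation}\label{normal}
H_U=\omega\cdot I+\tfrac12A(\theta)I\cdot I,\qquad A=Dh^{-1}Dh^{-\mathsf T},\qquad\|A-1\|_\delta\leq\tfrac1{50}.
\end{equation}

\begin{lem}\label{lemUnique}
If $H_U$ has a regular torus of frequency $\omega$, then it is the only invariant graph whose orbits have rotation vector $\omega$.
\end{lem}

\begin{proof}
In the coordinates \eqref{coords} such a graph is given by $I=c+\nabla S(\theta)$ with $S$ periodic, and \eqref{normal} takes a constant value $e$ on it. Averaging over $\theta$ gives $e=\omega\cdot c+\frac12\av{AI\cdot I}$. Along an orbit on the graph, $I\cdot\dot\theta=e+\frac12AI\cdot I\geq e$, while the time average of $I\cdot\dot\theta$ is $c\cdot\omega$. So $\av{AI\cdot I}\leq0$, and $I\equiv0$.
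\end{proof}

\subsection{Kolmogorov's theorem in a thin strip}

The next statement is classical, cf.\ \cite[Theorem 1]{Sal}. We include the proof because the dependence on $\delta$ matters.

\begin{prop}\label{propKol}
Let $\omega$ be $(\gamma,\tau)$-Diophantine, $0<\delta\leq1$, and
\[
K(\theta,I)=a(\theta)+(\omega+b(\theta))\cdot I+\tfrac12A(\theta)I\cdot I,
\]
with $A$ symmetric and $a,b,A$ periodic and holomorphic on $\Sigma_{2\delta}$. Assume that
\[
\|A-1\|_{2\delta}\leq\tfrac14,\qquad\|a\|_{2\delta}\leq\lambda\delta^{2\tau+2},\qquad\|b\|_{2\delta}\leq\lambda\delta^{\tau+1}.
\]
If $\lambda$ is sufficiently small, then $K$ has an invariant Lagrangian torus $\xi\mapsto(\xi+w(\xi),I(\xi))$ carrying the flow $\dot\xi=\omega$, where $w$ and $I$ are periodic and holomorphic on $\Sigma_\delta$, and
\begin{equation}\label{kolbounds}
\|w\|_\delta\leq C\lambda\delta,\qquad\|Dw\|_\delta\leq C\lambda,\qquad\|I\|_\delta+\|\dw w\|_\delta\leq C\lambda\delta^{\tau+1}.
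\end{equation}
If $a=0$ and $b$ is constant, then also $\|I+\av A^{-1}b\|_\delta\leq C\lambda^2\delta^{\tau+1}$. The constant $C$ and the smallness condition depend only on $d,\gamma,\tau$.
\end{prop}

\begin{proof}
Suppose the bounds on $a$ and $b$ hold on $\Sigma_\sigma$, where $\delta\leq\sigma\leq2\delta$ and $\|A-1\|_\sigma\leq\frac12$. Let $0<\nu\leq\frac1{20}$. Define periodic functions $S,u$ of mean zero and $c\in\R^d$ by
\[
\dw S=\av a-a,\qquad\beta=c+\nabla S,\qquad B=b+A\beta,\qquad\av B=0,\qquad\dw u=B .
\]
By \eqref{russ} and Cauchy's inequality, the quantities $\delta^{-\tau-1}\beta$, $\delta^{-\tau-1}B$, $\delta^{-\tau}DB$, $\delta^{-1}u$ and $Du$ are $O(\nu^{-C}\lambda)$ on $\Sigma_{\sigma-3\nu\delta}$. If $\nu^{-C-1}\lambda$ is small, the symplectic substitution
\[
\theta=\xi+u(\xi),\qquad I=\beta(\theta)+(1+Du(\xi))^{-\mathsf T}J
\]
is defined for $\xi\in\Sigma_{\sigma-4\nu\delta}$. Up to a constant, it turns $K$ into a Hamiltonian of the same form, with
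\begin{gather*}
a_+=(b\cdot\beta+\tfrac12A\beta\cdot\beta)(\theta),\qquad b_+=(1+Du)^{-1}\big(B(\xi+u)-B(\xi)\big),\\
A_+=(1+Du)^{-1}A(\theta)(1+Du)^{-\mathsf T}.
\end{gather*}
Thus $\lambda$ is replaced by $O(\nu^{-2C}\lambda^2)$, and $\|A-1\|$ grows by $O(\nu^{-C}\lambda)$.

We iterate with $\nu=2^{-n}/20$, $n\geq0$, losing less than $\delta/2$ of the strip in total. The successive values of $\lambda$ satisfy $\lambda_{n+1}\leq C_1^{n+1}\lambda_n^2$. For small $\lambda$ this gives $\sum_{n\geq0}C_1^n\lambda_n=O(\lambda)$ and $\sum_{n\geq1}C_1^n\lambda_n=O(\lambda^2)$. The images of $\{J=0\}$ therefore converge to an invariant Lagrangian torus with the stated bounds on $w$, $Dw$ and $I$, and $I$ differs from the first $\beta$ by $O(\lambda^2\delta^{\tau+1})$. If $a=0$ and $b$ is constant, that $\beta$ equals $-\av A^{-1}b$. Finally, $\dw w=b+AI$ by Hamilton's equations.
\end{proof}

\subsection{Flight maps}

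Consider a regular torus of width $\delta\leq1$, a time $T>0$, and the beam of velocities of radius
\begin{equation}\label{Ddef}
D=c_1\delta/T,
\end{equation}
where $c_1=c_1(d)\in(0,1)$ is small. For real $\theta$ and $Y\in\mathbb C^d$, let $(\theta_t,I_t)$ be the orbit of \eqref{normal} starting at $(\theta,DY)$, and put $q_t=h(\theta_t)$.

\begin{lem}\label{lemFlight}
For real $|t|\leq T$ and $|Y|<1$ the orbit exists, is holomorphic in $Y$, and
\begin{equation}\label{flight}
|I_t-DY|\leq\tfrac1{20}D|Y|,\qquad|q_t-h(\theta+t\omega)-tDY|\leq\tfrac1{10}|t|D|Y| .
\end{equation}
For $t\neq0$, the map $\Theta(Y)=(q_t-h(\theta+t\omega))/(tD)$ is a diffeomorphism of the real ball $|Y|<\frac12$ onto its image. On $|Y|\leq\frac14$ and its image, the derivatives of order $n$ of $I_t/D$, $\Theta$ and $\Theta^{-1}$ are bounded in terms of $n$ and $d$ alone.
\end{lem}

\begin{proof}
As long as $\theta_t\in\Sigma_{\delta/2}$ and $|I_t|\leq2D|Y|$, Cauchy's inequality gives $|\dot I|\leq C|I|^2/\delta$. Hence $|I_t-DY|\leq4Cc_1D|Y|\leq D|Y|/20$. From $\dot\theta=\omega+AI$ we then get $|\theta_t-\theta-t\omega-tDY|\leq|t|D|Y|/12$, so $\theta_t\in\Sigma_{2c_1\delta}$. The two conditions therefore persist for $|t|\leq T$, and \eqref{flight} follows from the bound on $Dh-1$. Thus $\Theta-\id$ is bounded by $\frac1{10}$ on the complex unit ball, and its derivative is bounded by $\frac15$ on $|Y|\leq\frac12$. The remaining claims follow from Cauchy's inequalities and the inverse function theorem.
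\end{proof}

\section{Loss of memory}\label{secMemory}

\subsection{Statement of the main estimate}

Let $U$ be a real trigonometric polynomial with $|U|\leq1$, and let $\Omega\subset B_{R+1}$ be compact. Suppose that for each $\omega\in\Omega$ we are given a regular torus $\{p=P^\omega(q)\}$ of $H_U$, of frequency $\omega$ and width $\delta\leq1$, such that
\begin{equation}\label{lip}
|P^\omega(q)-\omega|\leq1,\qquad|P^\omega(q)-P^{\omega'}(q)-(\omega-\omega')|\leq\tfrac12|\omega-\omega'|
\end{equation}
for all $q\in\T^d$ and $\omega,\omega'\in\Omega$. Let $W$ be a real trigonometric polynomial with $\sum_k|\widehat W(k)|\leq1$ and $\widehat W(k)=0$ for $|k|\leq Q$. Define
\[
X_T(q,p)=\int_0^TW(q_t)\,dt,
\]
where $(q_t,p_t)$ is the orbit of $H_U$ starting at $(q,p)$.

\begin{prop}\label{propMemory}
Let $\mu,M>0$. Assume that $Q\delta\geq Q^\mu$ and that $Q$ is sufficiently large in terms of $\mu$. Then, for $0<T\leq Q^{2d}$,
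\begin{equation}
\int_\Omega\int_{\T^d}X_T(q,P^\omega(q))^2\,dq\,d\omega\leq C\big(T\delta\,\|W\|_{L^2}^2+Q^{-M}\big),
\end{equation}
where $C$ depends only on $d,R,\mu,M$.
\end{prop}

The trivial bound is of order $T^2\|W\|_{L^2}^2$. The proposition says that $W(q_t)$ behaves like a random signal with correlation time at most $\delta$. No smoothness of $\Omega$ is assumed. The proof compares long flights in narrow beams with shorter flights in wider beams.

\subsection{A single beam}

Put $\cN_\omega(\Delta)=\{(q,p):|p-P^\omega(q)|\leq\Delta\}$ and $N=\lfloor(Q\delta)^{1/2}\rfloor$. We may assume $N\geq8$. Integrals over phase space are taken with respect to Liouville measure.

\begin{lem}\label{lemBeam}
Let $\omega\in\Omega$, $T>0$, and let $D$ be as in \eqref{Ddef}. For every $n\geq1$,
\[
\int_{\cN_\omega(D/20)}X_T^2\leq3N\int_{\cN_\omega(D/5)}X_{T/N}^2+C(d,n)\,T^2D^dN^{-n}.
\]
\end{lem}

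\begin{proof}
Fix a smooth $\zeta:\R^d\to[0,1]$, equal to one on $B_{1/16}$ and supported in $B_{1/8}$. In the coordinates \eqref{coords}, the weight $\zeta(I/D)$ equals one on $\cN_\omega(D/20)$. By \eqref{flight}, orbits starting in its support stay in $\{|I|\leq D/7\}\subset\cN_\omega(D/5)$ for $|t|\leq T$.

For distinct $t,t'\in[0,T]$ consider
\[
\Gamma(t,t')=\int\zeta(I/D)\,W(q_t)W(q_{t'})\,d\theta\,dI .
\]
We use the state $(\theta,DY)$ at time $t$ as the integration variable. By Liouville's theorem,
\[
\Gamma(t,t')=D^d\int_{\T^d}W(h(\theta))\int_{|Y|\leq1/4}\zeta(I_{-t}/D)\,W(q_{t'-t})\,dY\,d\theta ,
\]
and the factor $\zeta(I_{-t}/D)$ is supported in $|Y|\leq\frac17$. Fix $\theta$ and substitute $Z=\Theta(Y)$, where $\Theta$ is the map of Lemma \ref{lemFlight} at time $t'-t$. The inner integral becomes
\[
\int_{\R^d}F(Z)\,W\big(x+(t'-t)DZ\big)\,dZ,\qquad x=h(\theta+(t'-t)\omega),
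\]
where $F$ is supported in $B_1$ and has uniformly bounded derivatives of each order. Expanding $W$ in its Fourier series and integrating by parts, we obtain
\[
|\Gamma(t,t')|\leq C(d,n)\,D^d\,(QD|t-t'|)^{-n}.
\]
If $|t-t'|\geq T/N$, then $QD|t-t'|\geq c_1Q\delta/N\geq c_1N$.

Now split $[0,T]$ into $N$ equal intervals, and write $X_T=\sum_iX^{(i)}$ accordingly. In $\int\zeta X_T^2$, the pairs of non-adjacent intervals contribute $O(T^2D^dN^{-n})$. The other pairs contribute at most $3\sum_i\int\zeta\,(X^{(i)})^2$. Each $X^{(i)}$ is $X_{T/N}$ composed with the flow at a time in $[0,T]$. By Liouville's theorem, $\int\zeta\,(X^{(i)})^2\leq\int_{\cN_\omega(D/5)}X_{T/N}^2$.
\end{proof}

\subsection{Proof of Proposition \ref{propMemory}}

Set $\cU(\Delta)=\bigcup_{\omega\in\Omega}\cN_\omega(\Delta)$ and
\[
\mathcal I(T)=\int_{\cU(\Delta_T)}X_T^2,\qquad\Delta_T=\min\Big(1,\frac{c_1\delta}{40T}\Big).
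\]
Orbits starting in $\cU(1)$ stay in a bounded region depending only on $R$. The Cauchy--Schwarz inequality and Liouville's theorem therefore give
\begin{equation}\label{base}
\mathcal I(T)\leq CT^2\|W\|_{L^2}^2 .
\end{equation}

Let $T>\delta$, so that $D<1$ and $\Delta_T=D/40$. Choose a maximal $D/100$-separated subset $\Omega'\subset\Omega$; it has $O(D^{-d})$ elements. By \eqref{lip}, the sets $\cN_\omega(D/20)$, $\omega\in\Omega'$, cover $\cU(D/40)$, and the sets $\cN_\omega(D/5)$, $\omega\in\Omega'$, have overlap bounded in terms of $d$. Also $D/5\leq\Delta_{T/N}$, because $N\geq8$. Summing Lemma \ref{lemBeam} over $\Omega'$ yields
\begin{equation}\label{recursion}
\mathcal I(T)\leq CN\,\mathcal I(T/N)+CT^2N^{-n}\qquad(T>\delta).
\end{equation}

Let $l\geq0$ be minimal with $TN^{-l}\leq\delta$. Since $T/\delta\leq Q^{2d+1}$ and $N\geq Q^{\mu/2}/2$, the number $l$ is bounded in terms of $d$ and $\mu$. Applying \eqref{recursion} $l$ times and then \eqref{base}, we get
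\[
\mathcal I(T)\leq CN^l(TN^{-l})^2\|W\|_{L^2}^2+CT^2N^{-n}\leq CT\delta\|W\|_{L^2}^2+CQ^{-M}
\]
for suitably large $n$. Finally, for fixed $q$ the map $\omega\mapsto P^\omega(q)$ has a $2$-Lipschitz inverse, by \eqref{lip}. The integral in the proposition is thus at most $2^d\,\mathcal I(T)$. \hfill$\square$

\section{Convergence to the KAM tori}\label{secConv}

\subsection{Sets of good frequencies}

Write $r=3d/2+s$; we may assume $0<s\leq1$. The parameters are chosen in the following order. First, $\eta>0$ is small in terms of $d$ and $s$, and $\tau=d-1+\eta$. Next, $\gamma>0$ is so small that the compact set $\Omega_0$ of $(\gamma,\tau)$-Diophantine vectors in $B_{R+1}$ satisfies
\begin{equation}\label{Omega0}
|B_{R+1}\setminus\Omega_0|<2^{-d-1}\ve .
\end{equation}
Then $Q_0$ is taken large in terms of all previous parameters, and we set
\[
Q_{j+1}=Q_j^{1+2\eta},\qquad\delta_j=Q_j^{-1-\eta},\qquad\lambda_j=Q_j^{-s/2}.
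\]
Last, the bound $c\leq1$ on $\|V\|_{H^r}$ is taken small. In particular $\sum_k|\widehat V(k)|\leq1$.

Put $V_0=0$, and for $j\geq1$ let $V_j$ be the part of the Fourier series of $V$ with $|k|\leq Q_j$. For $\omega\in\Omega_0$ put $h_0=\id$ and $P_0^\omega=\omega$.

\begin{prop}\label{propInd}
There are compact sets $\Omega_0=\Omega_1\supset\Omega_2\supset\cdots$, with $|\Omega_j\setminus\Omega_{j+1}|\leq Q_j^{-\eta/2}$, such that the following holds for all $j\geq1$ and $\omega\in\Omega_j$. The Hamiltonian $H_{V_j}$ has a regular torus $\{p=P_j^\omega(q)\}$ of frequency $\omega$ and width $\delta_j$, parametrized by $h_j=h_{j-1}\circ(\id+w_j)$, and
\begin{equation}\label{indbounds}
\begin{gathered}
\|w_j\|_{\delta_j}\leq\lambda_j\delta_j,\qquad\|Dw_j\|_{\delta_j}\leq\lambda_j,\qquad\|\dw w_j\|_{\delta_j}\leq\lambda_j\delta_j^{\tau+1},\\
\|(P_j^\omega-P_{j-1}^\omega)\circ h_j\|_{\delta_j}\leq\lambda_j\delta_j^{\tau+1}.
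\end{gathered}
\end{equation}
\end{prop}

The last norm refers to the holomorphic extension from $\R^d$. Observe that \eqref{indbounds} itself implies $\|Dh_j-1\|_{\delta_j}\leq2\sum_{i\leq j}\lambda_i\leq(100d)^{-1}$.

The proof is by induction. For $j=1$ we apply Proposition \ref{propKol} with $a=V_1$, $b=0$, $A=1$ and $\delta=\delta_1$, which is possible when $c$ is small. Assume from now on that the tori have been constructed up to level $j\geq1$.

\subsection{Two lemmas}

\begin{lem}\label{lemLip}
For each $l\leq j$, the family $(P_l^\omega)_{\omega\in\Omega_l}$ satisfies \eqref{lip}.
\end{lem}

\begin{proof}
The first inequality follows by summing the last bound in \eqref{indbounds}. For the second, let $\Delta=|\omega-\omega'|>0$. Let $i$ be the largest index in $\{1,\dots,l\}$ with $\Delta\leq\lambda_i^{1/2}\delta_i^{\tau+1}$, and put $i=0$ if there is none. We claim that
\begin{equation}\label{lipi}
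|P_i^{\omega'}-P_i^\omega-(\omega'-\omega)|\leq\Delta/4 .
\end{equation}
This is trivial for $i=0$. Otherwise, use the coordinates \eqref{coords} of the torus $P_i^\omega$, and write $\omega\cdot I=(\omega'+b)\cdot I$ with $b=\omega-\omega'$. Proposition \ref{propKol} applies with frequency $\omega'$, $a=0$, $\delta=\delta_i/2$ and $\lambda=\Delta\delta^{-\tau-1}=O(\lambda_i^{1/2})$. It gives an invariant graph of frequency $\omega'$ on which $I=\av A^{-1}(\omega'-\omega)+O(\lambda\Delta)$. By Lemma \ref{lemUnique} this graph is $P_i^{\omega'}$. Since $P_i^{\omega'}-P_i^\omega=Dh_i^{-\mathsf T}I$, the claim follows.

If $i<l$, the later levels change the left side of \eqref{lipi} by at most
\[
2\sum_{n>i}\lambda_n\delta_n^{\tau+1}\leq4\lambda_{i+1}\delta_{i+1}^{\tau+1}\leq4\lambda_{i+1}^{1/2}\Delta\leq\Delta/4,
\]
by the maximality of $i$.
\end{proof}

For the rest of the inductive step put
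\[
Q=Q_j,\qquad\delta=\delta_{j+1},\qquad W=V_{j+1}-V_j ,
\]
so that $\|W\|_{L^2}\leq Q^{-r}$. We write $x\prec y$ if $x\leq Q^{C\eta}y$ with $C$ depending only on $d$. Constant factors and powers of $\log Q$ are absorbed in this notation, since $Q_0$ is large.

We estimate $W$ along the tori of level $j-1$, rather than $j$, because their width is much larger than the wavelength of $W$.

\begin{lem}\label{lemPrim}
There is a compact set $\Omega_{j+1}\subset\Omega_j$, with $|\Omega_j\setminus\Omega_{j+1}|\leq Q^{-\eta/2}$, such that for each $\omega\in\Omega_{j+1}$ there is a periodic holomorphic function $G$ with
\[
W\circ h_{j-1}=\av{W\circ h_{j-1}}+\dw G,\qquad\|G\|_{8\delta}\prec Q^{-d-1-s}.
\]
\end{lem}

\begin{proof}
We have $Q\delta_{j-1}=Q_{j-1}^\eta\geq Q^{\eta/2}$. By Lemma \ref{lemLip}, Proposition \ref{propMemory} applies to $U=V_{j-1}$ and the tori $(P_{j-1}^\omega)_{\omega\in\Omega_j}$. We take $M=2r+3$. Let $\Omega_{j+1}$ be the set of $\omega\in\Omega_j$ such that
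\begin{equation}\label{good}
\int_{\T^d}X_T(q,P_{j-1}^\omega(q))^2\,dq\leq Q^\eta\,T\delta_{j-1}Q^{-2r}
\end{equation}
for all $T\in2^{\Z}\cap[Q^{-2},Q^{2d}]$. This set is compact. By Markov's inequality its complement in $\Omega_j$ has measure $O(Q^{-\eta}\log Q)$, which is at most $Q^{-\eta/2}$.

Fix $\omega\in\Omega_{j+1}$, and let $f_k$ be the Fourier coefficients of $W\circ h_{j-1}$. Substituting $q=h_{j-1}(\theta)$ in \eqref{good} and using Parseval's identity, we find
\begin{equation}\label{parseval}
\sum_{k\neq0}|f_k|^2\Big(\frac{\sin(\pi Tk\cdot\omega)}{\pi k\cdot\omega}\Big)^2\prec TQ^{-1-2r}.
\end{equation}
Divide the vectors with $0<|k|\leq1/\delta$ into the classes
\[
E_T=\Big\{k:\ 0<|k|\leq\frac1\delta,\quad\frac1{4T}<|k\cdot\omega|\leq\frac1{2T}\Big\},\qquad T\in2^\Z .
\]
If $E_T$ is nonempty, then $T\in[Q^{-2},Q^{2d}]$, and \eqref{parseval} gives $\sum_{E_T}|f_k|^2\prec T^{-1}Q^{-1-2r}$. The numbers $k\cdot\omega$ with $|k|\leq1/\delta$, which include $0$, are $\gamma(\delta/2)^\tau$-separated. Hence $\#E_T\prec Q^{d-1}/T$. By the Cauchy--Schwarz inequality,
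\[
\sum_{k\in E_T}\frac{|f_k|}{|k\cdot\omega|}\prec T\Big(\frac{Q^{d-1}}T\Big)^{1/2}\Big(\frac{Q^{-1-2r}}T\Big)^{1/2}=Q^{d/2-1-r}=Q^{-d-1-s}.
\]

Now define $G(\theta)=\sum_{k\neq0}f_ke^{2\pi ik\cdot\theta}/(2\pi ik\cdot\omega)$. For $|k|\leq1/\delta$ the exponentials are bounded on $\Sigma_{8\delta}$, and there are $O(\log Q)$ classes, so these terms obey the required bound. For the other terms, note that $W$ is bounded by a constant on $\Sigma_{2/Q_{j+1}}$, and that $h_{j-1}$ maps $\Sigma_{1/Q_{j+1}}$ into this strip. Thus $|f_k|\leq Ce^{-2\pi|k|/Q_{j+1}}$. As $1/\delta=Q_{j+1}^{1+\eta}$, the terms with $|k|>1/\delta$ contribute $O(\exp(-Q^\eta))$ on $\Sigma_{8\delta}$.
\end{proof}

\subsection{Proof of Proposition \ref{propInd}}

Let $\omega\in\Omega_{j+1}$, and take $G$ from Lemma \ref{lemPrim}. Then $\|\nabla G\|_{6\delta}\prec Q^{-d-s}$. Since $w_j$ is real on $\R^d$ and $Dw_j$ is small, $\id+w_j$ maps $\Sigma_{4\delta}$ into $\Sigma_{6\delta}$. Put $\widetilde G=G\circ(\id+w_j)$. The chain rule gives
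\[
W\circ h_j=\mathrm{const}+\dw\widetilde G+a_0,\qquad a_0=-\big(\nabla G\circ(\id+w_j)\big)\cdot\dw w_j .
\]
By \eqref{indbounds} we have $\|\dw w_j\|_{\delta_j}\leq Q^{-d}$, and so
\[
\|\nabla\widetilde G\|_{4\delta}\prec Q^{-d-s},\qquad\|a_0\|_{4\delta}\prec Q^{-2d-s}.
\]

In the coordinates \eqref{coords} of the torus $P_j^\omega$, the Hamiltonian $H_{V_{j+1}}$ is, up to a constant,
\[
\omega\cdot I+\tfrac12AI\cdot I+\dw\widetilde G+a_0 .
\]
The symplectic shift $I=J-\nabla\widetilde G(\theta)$ cancels the term $\dw\widetilde G$ and leaves
\[
\big(a_0+\tfrac12A\nabla\widetilde G\cdot\nabla\widetilde G\big)+(\omega-A\nabla\widetilde G)\cdot J+\tfrac12AJ\cdot J .
\]
Because $Q^{-d}\prec\delta^{\tau+1}$, Proposition \ref{propKol} applies with some $\lambda\prec Q^{-s}$. It yields an invariant Lagrangian torus $\theta=\xi+w_{j+1}(\xi)$, $J=J(\xi)$, and we set $h_{j+1}=h_j\circ(\id+w_{j+1})$. By \eqref{coords},
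\[
(P_{j+1}^\omega-P_j^\omega)(h_{j+1}(\xi))=Dh_j(\theta)^{-\mathsf T}\big(J(\xi)-\nabla\widetilde G(\theta)\big).
\]
In view of \eqref{kolbounds}, all bounds in \eqref{indbounds} hold at level $j+1$ with $\lambda_{j+1}$ replaced by $Q^{-s+C\eta}$. For small $\eta$ this is less than $\lambda_{j+1}=Q^{-s(1+2\eta)/2}$. \hfill$\square$

\subsection{Proof of Theorem \ref{thmMain}}

Let $\Omega_\inf{}=\bigcap_j\Omega_j$. By \eqref{Omega0} and Proposition \ref{propInd}, we have $|B_{R+1}\setminus\Omega_\inf{}|<2^{-d}\ve$ for large $Q_0$. Fix $\omega\in\Omega_\inf{}$. From \eqref{indbounds} and Cauchy's inequality,
\[
\|h_j-h_{j-1}\|_{C^1(\T^d)}+\|P_j^\omega-P_{j-1}^\omega\|_{C^1(\T^d)}\leq C\lambda_j .
\]
So $h_j$ converges in $C^1$ to a diffeomorphism $h$, and $P_j^\omega$ converges in $C^1$ to a closed form $P^\omega$. Since $\nabla V_j\to\nabla V$ uniformly, we may pass to the limit in the integrated equations of motion. Hence $q(t)=h(\theta+t\omega)$, $p(t)=P^\omega(q(t))$ is an orbit of $H_V$ for every $\theta$, and the graph of $P^\omega$ is a KAM torus.

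The family $(P^\omega)_{\omega\in\Omega_\inf{}}$ inherits \eqref{lip}; in particular the union of its graphs is compact. Fix $q$. By Kirszbraun's theorem, $\omega\mapsto P^\omega(q)-\omega$ extends to a $\frac12$-Lipschitz map $f:\R^d\to B_1$. The map $\id+f$ is a $\frac32$-Lipschitz bijection of $\R^d$, and the preimage of $B_R$ lies in $B_{R+1}$. The part of $\{q\}\times B_R$ not covered by the tori therefore has measure at most $(3/2)^d|B_{R+1}\setminus\Omega_\inf{}|<\ve$. Integration over $q$ completes the proof. \hfill$\square$

\section{Two counterexamples}\label{secCounter}

Both constructions rest on a classical obstruction, cf.\ \cite{Mac}. On an invariant graph of energy $E$ we have
\[
\tfrac12|v|^2-V(q)=\tfrac12|v-P(q)|^2+P(q)\cdot v-E ,
\]
and $P\cdot dq$ is closed. So every orbit $q_t$ on the graph, lifted to $\R^d$, minimizes the action between any two of its points. Summing the second variation over the $d$ coordinate directions gives
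\begin{equation}\label{second}
\int\Delta V(q_t)\,g(t)^2\,dt\leq d\int g'(t)^2\,dt
\end{equation}
for every Lipschitz function $g$ of compact support. In this section $\Delta$ is the Laplacian.

\subsection{Proof of Theorem \ref{thmSobolev}}

We may assume $d\leq r<3d/2$. Let $\chi\geq0$ be smooth, equal to one on $B_1$ and supported in $B_2$, and let $\chi_\rho$ be the periodization of $\chi(q/\rho)$. Define $V$ by
\[
\Delta V=C_2\rho^{d-2}(\chi_\rho-\av{\chi_\rho}).
\]
Then $|\widehat V(k)|\leq C_2\rho^{2d-2}|k|^{-2}|\widehat\chi(\rho k)|$. For fixed $C_2$ this gives $\|V\|_{H^r}=O(\rho^{3d/2-r})$, which tends to zero with $\rho$; so does $\sup|V|$.

Suppose an invariant graph meets $\T^d\times B_R$. The speed on it is at most $R+1$, and it contains an orbit with $q_0=0$. Take $g(t)=\max(0,1-|t|/L)$ with $L=c_2\rho^{1-d}$. We have $\chi_\rho(q_t)=1$ for $|t|\leq\rho/(R+1)$, and $\av{\chi_\rho}=O(\rho^d)$. For small $c_2=c_2(d,R)$ and small $\rho$, the left side of \eqref{second} is therefore at least $C_2\rho^{d-1}/(4R+4)$. The right side equals $2d\rho^{d-1}/c_2$. This is a contradiction if $C_2$ was chosen large. \hfill$\square$

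\subsection{Proof of Theorem \ref{thmHolder}}

We use a periodic Lorentz gas of weak scatterers with random signs, and compare it with a non-periodic one. For the general method of revealing a random medium along the orbit, see \cite{KP}.

Let $\chi(x)=\psi(|x|^2)$, where $\psi$ is smooth, non-increasing, supported in $[0,\frac1{16})$, and $\psi(0)>0$. The integral of $\Delta\chi$ along a line through the origin is $2(d-1)\int\psi'(t^2)\,dt<0$. So there is $c_0\in(0,\frac18)$ such that the integral is at most $-c_0$ along every line meeting $B_{c_0}$.

Fix $0<\eta<\min(1,3d/2-r)$ and $\kappa>0$ with $(d+5)\kappa<2\eta/(3d-3)$. Let $\rho\to0$ through reciprocals of integers, and put
\begin{gather*}
b=\rho^{3d/2-\eta},\qquad T=\rho^{1-d+2\eta/3-2\kappa},\qquad L=\rho^\kappa T,\\
V(q)=b\sum_{z\in\rho\Z^d}\xi_z\,\chi\big((q-z)/\rho\big).
\end{gather*}
The signs $\xi_z=\pm1$ are symmetric, $\Z^d$-periodic in $z$, and otherwise independent. Subtracting the mean of $V$ does not affect the dynamics. We have $\|V\|_{C^r}=O(b\rho^{-r})\to0$, and
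\begin{equation}\label{scales}
b\rho^{-3/2}T^{3/2}=\rho^{-3\kappa},\qquad b\rho^{-3/2}L^{3/2}=\rho^{-3\kappa/2}.
\end{equation}
For integers $0\leq l<\lfloor T/L\rfloor$, let $g_l(t)=\sin(\pi(t-lL)/L)$ on $J_l=[lL,(l+1)L)$ and $g_l=0$ elsewhere. The initial data whose orbits satisfy \eqref{second} for all these $g_l$ form a closed set $\mathcal M$, which contains all invariant graphs.

By the Borel--Cantelli lemma, almost every $p_0$ has rationally independent coordinates and satisfies
\begin{equation}\label{simult}
\dist(m,\R p_0)\geq c\,|m|^{-1/(d-1)-\kappa}\qquad(m\in\Z^d\setminus\{0\})
\end{equation}
for some $c>0$. We show that, for such $p_0$ and every $q_0$, the probability that $(q_0,p_0)\in\mathcal M$ tends to zero. By Fubini's theorem and dominated convergence, the expected measure of $\mathcal M\cap(\T^d\times B_R)$ then tends to zero, and the theorem follows. The constants below may depend on $p_0$.

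\medskip
\emph{Step 1: Encounters.} The scatterers are the balls $z+B_{\rho/4}$. For every choice of signs, periodic or not, $|p_t-p_0|=O(bT/\rho)=o(1)$ on $[0,T+1]$. Hence the lifted orbit enters each scatterer at most once, spends time $O(\rho)$ in it, and meets $O(1+t/\rho)$ scatterers in a time interval of length $t$. Over a time $O(\rho)$ it deviates from a straight line by $O(b\rho)$.

Consider first the medium in which \emph{all} signs $\xi_z$, $z\in\rho\Z^d$, are independent. We condition on the sign of the scatterer containing $q_0$, if there is one. The signs $\xi_1,\xi_2,\dots$ of the scatterers entered later, at times $t_1<t_2<\cdots$, are independent and symmetric. We call a quantity indexed by $k$ predictable if it is determined by $\xi_1,\dots,\xi_{k-1}$. Comparison with the straight line at entry shows that the $k$th encounter changes the momentum by $b\xi_k\alpha_k+O(b^2)$, with $\alpha_k$ bounded and predictable. In the same way,
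\begin{equation}\label{Ml}
\int\Delta V(q_t)\,g_l(t)^2\,dt=\frac b\rho\Big(M_l+O(1+bL/\rho)\Big),\qquad M_l=\sum_{t_k\in J_l}\xi_k\beta_k .
\end{equation}
Here $\beta_k$ is $\rho^{-1}$ times the time integral of $\Delta\chi((\cdot-z_k)/\rho)\,g_l^2$ along that line, where $z_k$ is the centre of the scatterer. It is bounded and predictable.

\medskip
\emph{Step 2: Periodicity is not seen.} Put $u=\rho^{-\kappa}b(T/\rho)^{1/2}$; note that $b+b^2T/\rho=o(u)$. By Doob's inequality, $|p_t-p_0|\leq u$ on $[0,T]$ with probability $1-O(\rho^{2\kappa})$. On this event, by \eqref{scales},
\[
|q_t-q_0-tp_0|\leq uT=\rho^{1-4\kappa}.
\]
If two visited scatterers differed by $m\in\Z^d\setminus\{0\}$, we would have $|m|=O(T)$ and $\dist(m,\R p_0)\leq3\rho^{1-4\kappa}$. But \eqref{simult} bounds this distance from below by $c\rho^{1-2\eta/(3d-3)+(d+1)\kappa}$, which is larger by the choice of $\kappa$. So with probability tending to one, the orbit meets no two congruent scatterers up to time $T$. Until it does so, its law is the same in the periodic and in the independent medium. It remains to treat the independent medium.

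\medskip
\emph{Step 3: Violation of \eqref{second}.} The linear flow with velocity $p_0$ is minimal on $\T^d$. Hence there is $\Lambda$ such that each of its orbit segments of duration $\Lambda$ passes within $c_0/2$ of $\Z^d$. After rescaling by $\rho$, Step 1 shows that every time interval of length $C\rho$ contains an encounter whose entry line passes within $c_0\rho$ of the centre. In the middle half of $J_l$ such encounters have $|\beta_k|\geq c$. Thus, for all signs,
\[
cL/\rho\leq\sum_{t_k\in J_l}\beta_k^2\leq CL/\rho .
\]
Condition on the signs met before time $lL$. The martingale sum $M_l$ then has mean zero, second moment at least $cL/\rho$, and fourth moment $O((L/\rho)^2)$. By the H\"older and Paley--Zygmund inequalities, $M_l\geq c'(L/\rho)^{1/2}$ with conditional probability at least $c'>0$.

The error term in \eqref{Ml} is $o((L/\rho)^{1/2})$. On this event, \eqref{scales} therefore gives
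\[
\int\Delta V(q_t)\,g_l(t)^2\,dt\geq\tfrac12c'\,b\rho^{-3/2}L^{1/2}=\frac{c'\rho^{-3\kappa/2}}{2L}>\frac{d\pi^2}{2L}=d\int(g_l')^2\,dt
\]
for small $\rho$. The probability that \eqref{second} holds for every $g_l$ is thus at most $(1-c')^{\lfloor T/L\rfloor}$. This tends to zero, since $T/L=\rho^{-\kappa}$. \hfill$\square$

\end{document}
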